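\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem*{Main}{Main Theorem}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Emp}[Thm]{}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Gal}{Gal}
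\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Jacobians of Shimura curves]{Multiplicative subgroups and optimal
quotients of Jacobians of Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Introduction}

The covering $X_1(N)\to X_0(N)$ gives rise to a finite subgroup of multiplicative
type in the Jacobian $J_0(N)$, called the Shimura subgroup. Ogg conjectured, and
Mazur proved in \cite{Ma}, that for prime $N$ it is the largest such subgroup.
A closely related conjecture of Stevens \cite{St} says that in an isogeny class of
elliptic curves over $\Q$ the optimal quotient of $J_1(N)$ is the curve of smallest
Faltings height.

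Vatsal \cite{Va2} extended Mazur's theorem to all $N$, for subgroups $\mu_n$ such that
$n$ is odd and $J_0(N)$ is semistable at the primes dividing $n$. He deduced Stevens'
conjecture for semistable curves, up to an isogeny of $2$-power degree. His proof uses
Heegner points to construct unramified extensions of ring class fields, and then excludes
these extensions by means of Hida's theorem on Hecke $L$-values modulo $\ell$. For modular
curves one now also has the unbounded denominators theorem \cite{CDT}, which recognizes
congruence covers by their $q$-expansions.

A Shimura curve has no $q$-expansions. Over $\Q$ its elliptic quotients can be compared
with those of $J_0(N)$ (see \cite{RT,Pa}), but the formulas involve error terms at the
primes dividing the degrees of rational isogenies, and these are the primes which matter
here. Over other totally real fields there is no modular curve to compare with, and to our
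knowledge both questions have been open.

In this paper we treat them for Shimura curves of arbitrary Eichler level over an arbitrary
totally real field, at all primes and without semistability assumptions. It turns out that
the literal analogue of Ogg's conjecture is false, and that in Stevens' conjecture the
height has to be corrected at the primes of $p$-adic uniformization. Both facts are
explained by a single inequality.

Let $F\subset\mathbb R$ be a totally real field of degree $d$. Let $B$ be a quaternion
division algebra over $F$, split at the given real place and ramified at the other ones.
Let $\fD$ be its discriminant and $s$ the number of primes dividing $\fD$, so that $d+s$ is
odd. Let $\cO\subset B$ be an Eichler order of level $\fN$, let $M$ be the Shimura curve over
$F$ of level $\wh F^\times\wh\cO^\times$, and let $J$ be its Jacobian. For each open subgroup
$U\subset\wh\cO^\times$ we have a Shimura curve $M_U\to M$ with Jacobian $J_U$. The
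{\em Shimura subgroup} $\Sigma\subset J(\ov\Q)$ is the union of the kernels of the pull-back
maps $J\to J_U$.

Given a surjective homomorphism $\pi:J\to A_0$ of abelian varieties over $F$, we call an
isogeny $A\to A_0$ a {\em congruence isogeny} if for some $U$ the composition
$J_U\to J\to A_0$ lifts to $A$. For an abelian variety $A$ over $F$, let $h(A)$ be the
Faltings height of its N\'eron model and $\Phi_\fp(A)$ the group of geometric components of
the fiber at $\fp$. We set
$$\fh(A):=2d\cdot h(A)-\sum_{\fp|\fD}\log|\Phi_\fp(A)|.$$

\begin{Main}
Let $A\xrightarrow{\psi}A'\xrightarrow{\psi'}A_0$ be isogenies over $F$, where $\psi$ has
prime degree. If $\psi'$ is a congruence isogeny and $\psi'\psi$ is not, then
$\fh(A)>\fh(A')$.
\end{Main}

We call a finite subgroup $W\subset J$, defined over $F$, {\em multiplicative} if its Cartier
dual is constant and the isogeny $(J/W)^\vee\to J^\vee=J$ is \'etale on N\'eron models. (For
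$W$ of $\ell$-power order the second condition follows from the first by \cite{Ra}, if the
primes above $\ell$ are good for $J$ and have ramification index less than $\ell-1$.) At a
prime $\fp|\fD$ the variety $J$ is uniformized by a torus. We say that $W$ is {\em toric at
$\fp$} if it comes from a finite subgroup of this torus.

\begin{ThmA}
Let $W\subset J$ be a multiplicative subgroup of $\ell$-power order. Let $t$ be the number of
primes $\fp|\fD$ such that $N\fp\equiv\pm1\pmod\ell$ and $W$ is not toric at $\fp$. If
$2t<d+s$, then $W\subset\Sigma$. In particular, if $s<d$, then $\Sigma$ contains every
multiplicative subgroup of $J$.
\end{ThmA}

The bound cannot be relaxed in general. In \ref{SS:ex} we give an example with $2t=d+s+1$
in which $J$ contains $\mu_5$, although $\Sigma$ has no $5$-torsion.

\begin{ThmB}
Let an elliptic curve $E_0$ over $F$ be an optimal quotient of $J$, and embed it in $J$ by
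duality. Then the function $\fh$ attains its minimum on the isogeny class of $E_0$ at exactly
one curve $E_*$, and $E_*$ is the quotient of $E_0$ by a cyclic subgroup of $E_0\cap\Sigma$.
In particular, $E_0$ and $E_*$ are connected by an isogeny whose degree involves only primes
dividing
$$6\prod_{v|\fN}Nv\,(Nv-1)\prod_{\fp|\fD}N\fp\,(N\fp+1).$$
\end{ThmB}

Here is an outline of the argument. Pulling back $\psi'\psi$, we get an abelian covering of
$M$, and its fibers over special points define classes in Galois cohomology. We first show
that these classes are not all zero. Otherwise the Frobenius elements at supersingular points
would give a function on $\SL_2(\Q_p)$ which is invariant under a lattice and under an
infinite compact group, hence is constant. This device is due to Vatsal \cite{Va1,Va2}.
Ihara's gluing argument \cite{Ih} and a theorem of Prasad and Rapinchuk \cite{PR} would then
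imply that the covering is a congruence one.

Next we apply Kolyvagin's derivative operators \cite{Ko} (see \cite{Gr,Ho}, and \cite{Ne}
for Shimura curves). We obtain a non-zero Kolyvagin system with coefficients in a twist of the
one-dimensional module $\Ker\psi$. By a principle of Mazur and Rubin \cite{MR}, such a system
can exist only if the Selmer group is larger than the dual Selmer group. The difference of
their dimensions is a sum of local terms, and it is at most
$(\fh(A)-\fh(A'))/\log\deg\psi$. The primes dividing $\fD$ contribute their component groups
because they split completely in ring class fields. No $L$-functions are used.

The paper has four sections. The first collects the facts which we need about Shimura curves
and isogenies. The second proves the non-vanishing, and the third the Main Theorem. In the
last one we deduce Theorems A and B and construct the example.

Theorem B locates $E_0$ only up to a congruence isogeny. This isogeny can be non-trivial (see
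Remark \ref{R:14}), and we do not determine it. Also, unlike \cite{CDT}, our method says
nothing about non-abelian coverings.

\medskip
\centerline{\bf Notation and conventions}

1) We take $\ov\Q\subset\mathbb C$ and denote the complex conjugation by $\iota$. The absolute
Galois group of a field $E$ is $G_E$.

2) A hat denotes the tensor product with $\wh\Z$. The reduced norm is $\nrd$, and $B^1$ is its
kernel. For $\fq\nmid\fD\fN$ we identify $\cO_\fq$ with $\mathrm{Mat}_2(\cO_{F_\fq})$, choose a
uniformizer $\varpi_\fq$, and put $h_\fq:=\mathrm{diag}(1,\varpi_\fq)$ and $q:=N\fq$.

3) Our curves need not be geometrically connected. The Jacobian classifies divisors which have
degree zero on each geometric component.

4) For an abelian variety $A$, let $\omega_A$ be the module of invariant differential forms of
top degree on its N\'eron model. Thus $d\cdot h(A)$ is the arithmetic degree of $\omega_A$ with
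its $L^2$-metrics.

\tableofcontents

\section{Preliminaries}

\subsection{Shimura curves}

\begin{Emp}\label{E:cm}
Let $\cH$ be the upper half-plane. The curve $M_U$ is smooth, projective and connected over
$F$, and
$$M_U(\mathbb C)=B^\times\backslash\bigl((\mathbb C\smallsetminus\mathbb R)\times
\wh B^\times/U\bigr).$$
Its geometric components are indexed by $F_+^\times\backslash\wh F^\times/\nrd U$, and for
$z\in\cH$ the point $[z,g]$ lies on the component $\nrd g$. Let $K\subset B$ be a totally
imaginary quadratic extension of $F$, and let $z\in\cH$ be the fixed point of $K^\times$. By
Shimura's reciprocity law, the points $[z,g]$ are defined over $K^{ab}$, and an idele
$b\in\wh K^\times$ acts through the (suitably normalized) Artin map by $[z,g]\mapsto[z,bg]$.
\end{Emp}

\begin{Emp}\label{E:cher}
Let $\fp|\fD$. By Cherednik's theorem (see \cite{Ch} and \cite[\S5]{Var}), over the unramified
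quadratic extension of $F_\fp$ the curve $M$ becomes a disjoint union of quotients of the
$\fp$-adic upper half-plane by discrete groups. Hence $J$ has split toric reduction over this
extension. The same is true of every abelian variety $A$ isogenous to a quotient of $J$. In
particular, the Tamagawa number of $A$ over this extension is $|\Phi_\fp(A)|$.
\end{Emp}

We fix from now on a sufficiently small open subgroup $U=\prod U_v\subset\wh\cO^\times$. For
the following theorem see \cite[\S\S9--11]{Ca}, \cite{Ja} and \cite[\S3]{CV}, and also
\cite{Bu} when $F=\Q$. We denote by $\varphi$ the $q$-th power Frobenius morphism.

\begin{Thm}\label{T:red}
For all but finitely many primes $\fq$ such that $\varpi_\fq\in F^\times U$, the curves $M$ and
$M_U$ have good reduction at $\fq$, and the following holds.

a) The curve of level $U\cap h_\fq Uh_\fq^{-1}$ has a proper flat model, to which the two maps
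$\alpha[z,g]=[z,g]$ and $\beta[z,g]=[z,gh_\fq]$ with values in $M_U$ extend. Its special fiber
consists of two copies of that of $M_U$, crossing transversally at the supersingular points.
The pair $(\alpha,\beta)$ equals $(1,\varphi)$ on one copy and $(\varphi,1)$ on the other.

b) For each point $x$ of $M$ with reduction $\bar x$, the divisor $T_\fq x$ reduces to
$\varphi\bar x+q\,\varphi^{-1}\bar x$. On the reduction of $J$ we have
$T_\fq=\varphi+\varphi^\vee$, where $\varphi\varphi^\vee=q$.

c) Let $B'$ be the totally definite quaternion algebra of discriminant $\fD\fq$. The set of
supersingular points of $M_U$ is
$B'^\times\backslash\wh B'^\times/U^\fq\cO_{B'_\fq}^\times$. This description is compatible with
shrinking $U^\fq$ and with the adelic action outside $\fq$. Two supersingular points lie on the
same geometric component if and only if their reduced norms agree in
$F_+^\times\backslash\wh F^\times/\nrd U$. If $\fq$ is inert in $K$, then the points $[z,g]$ of
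\ref{E:cm} have supersingular reduction.
\end{Thm}

\subsection{Congruence isogenies}

\begin{Emp}\label{E:nu}
Let $\theta:A\to A_0$ be an isogeny with kernel $D$. By duality, $\theta$ is a congruence
isogeny if and only if $\pi^\vee(\Ker\theta^\vee)\subset\Sigma$. Fix $g_0\in\wh B^\times$, let $X$ be
the geometric component of $M_U$ containing the image of $\cH\times\{g_0\}$, and set
$\Gamma:=B^1\cap g_0Ug_0^{-1}$. We get a homomorphism
$$\nu:\Gamma\to H_1(X,\Z)\to H_1(A_0,\Z)/\theta H_1(A,\Z)\cong D.$$
It is the monodromy of the covering of $X$ induced by $\theta$.
\end{Emp}

\begin{Lem}\label{L:cong}
If $\nu$ is trivial on a congruence subgroup of $\Gamma$, then $\theta$ is a congruence isogeny.
\end{Lem}

\begin{proof}
Suppose that $\nu$ is trivial on $\Gamma_1=B^1\cap g_0U_1g_0^{-1}$. By Chevalley's theorem
\cite{Che}, $(\cO_F^\times\cap U_1)^2$ is a congruence subgroup of $\cO_F^\times$. Hence
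$B^\times\cap g_0U_2g_0^{-1}\subset F^\times\Gamma_1$ for $U_2\subset U_1$ small enough. So the map
$J_{U_2}\to A_0$ lifts to $A$ on the Jacobian of one geometric component of $M_{U_2}$. The Galois
group permutes the components transitively, therefore the map lifts on all of $J_{U_2}$. The
lift is unique, so it is defined over $F$.
\end{proof}

\begin{Lem}\label{L:sigma}
If $\Sigma$ has an element of prime order $\ell\geq5$, then $\ell$ divides $Nv\,(Nv-1)$ for some
$v|\fN$, or $N\fp\,(N\fp+1)$ for some $\fp|\fD$.
\end{Lem}

\begin{proof}
Such an element gives a character of order $\ell$ of a group
$(B_+^\times\cap\wh F^\times g\wh\cO^\times g^{-1})/F^\times$, trivial on a congruence subgroup. For
each $\gamma$ in this group, $\gamma^2/\nrd\gamma$ lies in $B^1\cap g\wh\cO^\times g^{-1}$. So the
character is non-trivial on the latter group, and by strong approximation some $\cO_v^1$ has a
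continuous character of order $\ell$. This is impossible for $v\nmid\fD\fN$, because
$\SL_2(\cO_{F_v})$ is perfect if $Nv>3$ and is a pro-$\{2,3\}$-group otherwise. In the
remaining cases $\cO_v^1$ is an extension of a cyclic group of order $Nv-1$ (if $v|\fN$) or
$Nv+1$ (if $v|\fD$) by a pro-$p$-group, where $v|p$.
\end{proof}

The congruence subgroup property will be needed only for infinite sets of primes.

\begin{Thm}[{\cite[Thm. B]{PR}}]\label{T:PR}
Let $\cP$ be a set of primes of $F$ not dividing $\fD$. Suppose that $\cP$ contains all but
finitely many primes with a given Frobenius class in a given finite Galois extension of $F$.
Then every subgroup of finite index in the group of elements of $B^1$ integral outside $\cP$
contains a congruence subgroup.
\end{Thm}

(In \cite{PR} the Margulis--Platonov conjecture is assumed. It is known for $B^1$, see
\cite[\S9.2]{PlR}. The condition imposed there on the Frobenius class is empty for inner
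forms.)

\subsection{Local invariants of an isogeny}

\begin{Emp}
Let $\psi:A\to A'$ be an isogeny over a $p$-adic field $E$, and put
$$c_E(\psi):=|A'(E)/\psi A(E)|\big/|(\Ker\psi)(E)|.$$
If $c(A)$ and $c(A')$ denote the Tamagawa numbers over $E$, then by \cite[Lem. 3.8]{Sc}
\begin{equation}\label{EE:sch}
c_E(\psi)=|\omega_A/\psi^*\omega_{A'}|\cdot c(A')/c(A).
\end{equation}
\end{Emp}

\begin{Emp}
Now let $\psi:A\to A'$ be an isogeny of prime degree $\ell$ over $F$, where $A$ is isogenous to a
quotient of $J$. Define integers $\lambda_v\geq0$ and, for $\fp|\fD$, integers $e_\fp$ by
$$\ell^{\lambda_v}=|(\omega_A/\psi^*\omega_{A'})\otimes\cO_{F_v}|,\qquad
\ell^{e_\fp}=|\Phi_\fp(A')|/|\Phi_\fp(A)|.$$
Since $\psi^*$ multiplies the $L^2$-norm at each infinite place by $\sqrt\ell$, we have
\begin{equation}\label{EE:chi}
\chi(\psi):=\frac{\fh(A)-\fh(A')}{\log\ell}=-d+2\sum_v\lambda_v+\sum_{\fp|\fD}e_\fp.
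\end{equation}
\end{Emp}

\begin{Lem}\label{L:odd}
We have $e_\fp=1$ if $\Ker\psi$ is toric at $\fp$, and $e_\fp=-1$ otherwise. In particular,
$\chi(\psi)$ is odd.
\end{Lem}

\begin{proof}
Using \ref{E:cher}, write $A=\mathbb T/\Lambda$ with $\mathbb T$ a split torus. Then
$|\Phi_\fp(A)|$ is the index of the valuations of $\Lambda$ in the cocharacter lattice of
$\mathbb T$. In the first case $\psi$ preserves $\Lambda$ and enlarges the cocharacter lattice
with index $\ell$. In the second it preserves $\mathbb T$ and enlarges $\Lambda$ with index
$\ell$. Thus $\chi(\psi)\equiv d+s\pmod2$.
\end{proof}

\begin{Lem}\label{L:eig}
For a prime $v$ of $F$, set $\Lambda_v^{nr}:=A'(F_v^{nr})/\psi A(F_v^{nr})$. For all but finitely
many $\zeta\in\ov\F_\ell^\times$, the $\zeta$-eigenspace of the Frobenius automorphism on
$\Lambda_v^{nr}\otimes_{\F_\ell}\ov\F_\ell$ has dimension at most $\lambda_v$.
\end{Lem}

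\begin{proof}
Let $k_n$ be the extension of degree $n$ of the residue field $k_1$ of $v$, and let $F_n/F_v$ be
the corresponding unramified extension. For $j$ large, the points of $A'(F_v^{nr})$ which are
trivial modulo $v^j$ lie in $\ell A'(F_v^{nr})\subset\psi A(F_v^{nr})$. Hence
$\Lambda_v^{nr}=\mathbf C(\ov k_1)$, where $\mathbf C$ is the cokernel of the homomorphism
$\mathbf G\to\mathbf G'$ between the Greenberg realizations of level $j$ of the two N\'eron models
(see \cite[9.6]{BLR}). This is a smooth algebraic group over $k_1$, killed by $\ell$. Only
finitely many eigenvalues occur in its group of components. If $v\nmid\ell$, then
$\mathbf C^0=0$, and we are done.

If $v|\ell$, then $\mathbf C^0$ is a successive extension of, say, $b$ copies of $\mathbb G_a$.
By the normal basis theorem, every eigenspace of $\ov k_1\otimes_{\F_\ell}\ov\F_\ell$ has dimension
$[k_1:\F_\ell]$. So it remains to show that $b[k_1:\F_\ell]\leq\lambda_v$. By Lang's theorem, the
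image of $(\mathbf G')^0(k_n)$ has bounded index in $\mathbf C^0(k_n)$. Together with
(\ref{EE:sch}) this gives
$$|k_1|^{nb}=|\mathbf C^0(k_n)|\ll|A'(F_n)/\psi A(F_n)|\ll\ell^{n\lambda_v},$$
with constants independent of $n$. Now let $n\to\infty$.
\end{proof}

\section{Non-vanishing at special points}

\subsection{Auxiliary choices}\label{SS:choices}

\begin{Emp}
In this section and the next one we keep the assumptions of the Main Theorem. Set
$\ell:=\deg\psi$, $\theta:=\psi'\psi$, $C:=\Ker\psi$, $D:=\Ker\theta$ and $m:=|D|$. There is a
homomorphism $\rho:J\to A$ with $\theta\rho=m\pi$, and it maps $J[m]$ to $D$. For a field
$E\supset F$ we consider the Kummer map
$$\delta:J(E)\to H^1(E,J[m])\xrightarrow{\rho}H^1(E,D).$$
Thus $\delta(y)$ is the class of the $D$-torsor $\theta^{-1}(\pi y)$. It vanishes in $H^1(E,A)$.
\end{Emp}

\begin{Emp}
Let $S$ be the set of primes which divide $m\fD\fN$, or are bad for $J$, or satisfy
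$U_v\neq\cO_v^\times$. Let $S'\subset S$ consist of those which do not divide $\fD$. Choose a prime
$\fr\notin S$ with $F_\fr=\Q_p$ and $p$ odd. Choose a totally imaginary quadratic extension $K/F$
in which the primes dividing $\fD\fr$ are inert and the primes of $S'$ split. Embed $K$ in $B$, and
let $z$ be as in \ref{E:cm}. Since the primes dividing $\fN$ split in $K$, there exists
$g_0\in\wh B^\times$ with $g_{0,\fr}=1$ such that $g_{0,v}^{-1}\cO_{K,v}g_{0,v}\subset\cO_v$ for all
$v\neq\fr$. We use this $g_0$ in \ref{E:nu}.
\end{Emp}

\begin{Emp}\label{E:ring}
For an ideal $\mathfrak c$ of $\cO_F$, let $K[\mathfrak c]$ be the class field of $K$ corresponding to
$K^\times\wh F^\times(\wh\cO_F+\mathfrak c\wh\cO_K)^\times$. It is Galois over $F$, and $\iota$ acts
on $\Gal(K[\mathfrak c]/K)$ by inversion. The primes not dividing $\mathfrak c$ are unramified in
$K[\mathfrak c]/K$, and those among them which are inert in $K/F$ split completely.

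Let $w$ be a prime of $K$ above $S'$. Then $\Fr_w$ has infinite order in
$\Gal(K[\fr^\infty]/K)$. Indeed, if $\Fr_w^n=1$, then for each $j$ the ideal $(w/\bar w)^n$ has a
generator of the form $b/\bar b$ congruent to $1$ modulo $\fr^j$. These generators differ by
roots of unity in $K$, so one of them equals $1$, and $n=0$. Since $\Gal(K[\fr^\infty]/K)$
has an open subgroup which is a quotient of $\Z_p$, each non-zero power of $\Fr_w$ topologically
generates an open subgroup.
\end{Emp}

\begin{Emp}\label{E:a}
Let $n_0\geq1$ be such that $\zeta^{n_0}=1$ for all the exceptional $\zeta$ of Lemma \ref{L:eig} and
all $v\in S'$. Choose $a\in1+\fr\cO_{K_\fr}$, of norm $1$ and different from $1$, whose image in
$\Gal(K[\fr^\infty]/K)$ lies in the closed subgroup generated by $\Fr_w^{n_0}$ for every $w$ above
$S'$. We view $a$ as an element of $B^1_\fr=\SL_2(\Q_p)$ and of $\Gal(K^{ab}/K)$. We also lift it to
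an element of an inertia subgroup of $G_K$ at $\fr$, still denoted by $a$. Because $\nrd a=1$, the
points $[z,g]$ and $[z,ag]$ lie on the same geometric component at every level.
\end{Emp}

\begin{Emp}\label{E:P}
Let $L$ be the compositum of $K(J[m],D,\mu_{2m})$ and the totally real class field of $F$
corresponding to $F^\times(\wh F^\times\cap U)$. It is Galois over $F$ and unramified at $\fr$, so $a$
acts trivially on $L$. Let $\cP$ be the set of primes $\fq\notin S\cup\{\fr\}$ which are unramified in
$L$, have Frobenius conjugate to $\iota$ in $\Gal(L/F)$, and are not exceptional in Theorem
\ref{T:red}.

A prime $\fq\in\cP$ is inert in $K$, and it satisfies $\varpi_\fq\in F^\times U$ and $2m|q+1$. The
group $G_{K_\fq}$ acts trivially on $J[m]$, $D$ and $\mu_\ell$. On $J[m]$ we have
$\varphi^\vee=q\varphi^{-1}=-\varphi$. Hence $T_\fq$ kills $J[m]$, that is, $T_\fq/m$ is an endomorphism
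of $J$. For each $\fq\in\cP$ we fix an embedding $\ov\Q\subset\ov K_\fq$ and write $\Fr_\fq$ for a
Frobenius element of $G_{K_\fq}$. It acts on reductions as $\varphi^2$.
\end{Emp}

For $g\in\SL_2(\Q_p)$, the point $x_g:=[z,g_0g]$ of $M$ is defined over $K[\fr^j]$ for $j$ large,
and $ax_g=x_{ag}$. The aim of this section is to prove the following

\begin{Prop}\label{P:nonv}
There exist $g\in\SL_2(\Q_p)$ and $j\geq1$ such that $x_g$ is defined over $H:=K[\fr^j]$ and
$\delta(ax_g-x_g)\neq0$ in $H^1(H,D)$.
\end{Prop}

Until the end of the section we assume that the proposition is false. We will conclude that
$\theta$ is a congruence isogeny, contrary to the hypothesis.

\subsection{Supersingular points}

\begin{Emp}
Fix $\fq\in\cP$. The points $\tilde x_g:=[z,g_0g]$ of $M_U$ lie on $X$. They are rational over
$K_\fq$, since both $\cO_{K_\fq}^\times$ and $\varpi_\fq$ fix them. So $X$ has a smooth model over
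$\cO_{K_\fq}$, with special fiber $\ov X$ over $\F_{q^2}$. Let $Y$ be the \'etale $D$-torsor on this
model obtained by pulling back $\theta$ along $x\mapsto\pi(x-\tilde x_1)$, and let $\ov Y$ be its
special fiber. For $\bar x\in\ov X(\F_{q^2})$, let $f(\bar x)\in D$ be the element by which
$\varphi^2$ acts on the fiber of $\ov Y$ over $\bar x$. For $x,x'\in X(K_\fq)$ we have
$\delta(x-x')(\Fr_\fq)=f(\bar x)-f(\bar x')$.
\end{Emp}

\begin{Lem}\label{L:split}
Every supersingular point $\bar x$ of $\ov X$ is rational over $\F_{q^2}$ and satisfies
$f(\bar x)=0$.
\end{Lem}

\begin{proof}
By Theorem \ref{T:red} c), there exists $g_1\in\wh B'^\times$ such that $\tilde x_g$ reduces to
$[g_1g]$ for all $g\in\SL_2(\Q_p)$. By strong approximation for $B'^1$, these reductions exhaust the
supersingular points of $\ov X$. Thus we have to show that the locally constant function
$\Psi(g):=f([g_1g])$ vanishes.

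Let $Z\subset\SL_2(\Q_p)$ be the closed subgroup of left translations preserving $\Psi$. It contains
the projection to $\SL_2(\Q_p)$ of the group of elements of $g_1^{-1}B'^1g_1$ which lie in $U_v$ for
all $v\neq\fq,\fr$. As $B'$ is totally definite, this projection is a cocompact lattice, and it is
Zariski dense. By our assumption, $Z$ also contains $a$, which topologically generates an infinite
compact group. So the Lie algebra of $Z$ is non-zero and is invariant under a Zariski dense
subgroup. Hence $Z$ is open. Being also cocompact, it has finite index, and so $Z=\SL_2(\Q_p)$.
Therefore $\Psi$ is constant, and $\Psi(1)=0$.
\end{proof}

For a set $\mathcal Q\subset\cP$, let $\Gamma[\mathcal Q]$ be the group of elements of $B^1$ which lie
in $g_{0,v}U_vg_{0,v}^{-1}$ for all $v\notin\mathcal Q$.

\begin{Lem}\label{L:glue}
For each $\fq\in\cP$, the homomorphism $\nu:\Gamma\to D$ extends to a homomorphism
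$\nu_\fq:\Gamma[\fq]\to D$.
\end{Lem}

\begin{proof}
We use the notation of Theorem \ref{T:red} a). Set $X_0:=\alpha^{-1}(X)$ and $X':=\beta(X_0)$. The
special fiber of $X_0$ is the union of $\ov X$ and $\ov{X'}$, and $\varphi$ maps each of these two
curves to the other. Let $Y'$ be the \'etale $D$-torsor on the model of $X'$ with special fiber
$\varphi^*\ov Y$.

On the component $\ov{X'}$ both $\alpha^*Y$ and $\beta^*Y'$ are equal to $\varphi^*\ov Y$. On the
component $\ov X$ they are $\ov Y$ and $(\varphi^2)^*\ov Y$, and the Frobenius morphism of $\ov Y$ over
$\F_{q^2}$ identifies them. At a crossing point $\bar x$ the two identifications differ by
$f(\bar x)$, which is zero by Lemma \ref{L:split}. Hence $\alpha^*Y\cong\beta^*Y'$ on the special
fiber of $X_0$. Since the model is proper, the same is true on $X_0$.

Put $\Gamma':=B^1\cap g_0h_\fq Uh_\fq^{-1}g_0^{-1}$. We have shown that the monodromy $\Gamma'\to D$ of
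$Y'$ agrees with $\nu$ on $\Gamma\cap\Gamma'$. Now $\Gamma[\fq]$ is dense in $\SL_2(F_\fq)$, so it is
the amalgam of $\Gamma$ and $\Gamma'$ over $\Gamma\cap\Gamma'$ (see \cite[II, 1.4]{Se}).
\end{proof}

\subsection{Use of the congruence subgroup property}

\begin{Lem}\label{L:ext}
The homomorphism $\nu$ extends to $\Gamma[\cP]$.
\end{Lem}

\begin{proof}
Denote closures in $\wh B^1$ by a bar. By strong approximation, $\ov\Gamma=\prod_v\ov\Gamma_v$ is
compact and open, and $\ov{\Gamma[\mathcal Q]}$ is generated by $\ov\Gamma$ and the groups
$\SL_2(F_\fq)$ with $\fq\in\mathcal Q$. The subgroup generated by all the $\Gamma[\fq]$ is therefore
dense in $\Gamma[\cP]$. It contains the open subgroup $\Gamma$, so it equals $\Gamma[\cP]$.

It now follows from Lemma \ref{L:glue} that for each $\gamma\in\Gamma[\cP]$ the maps $\nu$ and
$x\mapsto\nu(\gamma x\gamma^{-1})$ agree on a congruence subgroup of $\Gamma$. Hence the graphs of the
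restrictions of $\nu$ to the congruence subgroups of $\Gamma$ form a basis of neighborhoods of the
identity for a group topology on $\Gamma[\cP]\times D$. The completion is a central extension
$$1\to D\to\mathcal E\to\ov{\Gamma[\cP]}\to1.$$
The closure of the graph of $\nu$ defines a homomorphic section $\xi$ over $\ov\Gamma$. The closure of
the graph of $\nu_\fq$ defines a section $\xi_\fq$ over $\ov{\Gamma[\fq]}$, which extends $\xi$.

Since $\SL_2(F_\fq)$ is perfect and the extension is central, $\xi_\fq(\SL_2(F_\fq))$ commutes with
every element of $\mathcal E$ whose image has trivial component at $\fq$. So for finite
$\mathcal Q$, the product of the restriction of $\xi$ to $\prod_{v\notin\mathcal Q}\ov\Gamma_v$ and of
the restrictions of the $\xi_\fq$ to $\SL_2(F_\fq)$, $\fq\in\mathcal Q$, is a homomorphic section
over $\ov{\Gamma[\mathcal Q]}$. These sections are compatible, and they split $\mathcal E$. We obtain
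a retraction $r:\mathcal E\to D$ which vanishes on the graph of $\nu$. Then $x\mapsto-r(x,0)$ is the
required extension.
\end{proof}

By Lemma \ref{L:ext} and Theorem \ref{T:PR}, $\nu$ is trivial on a congruence subgroup. By Lemma
\ref{L:cong}, $\theta$ is then a congruence isogeny. This contradiction proves Proposition
\ref{P:nonv}.

\section{Proof of the Main Theorem}

\subsection{Derived classes}

\begin{Emp}
Take $g$, $j$ and $H$ as in Proposition \ref{P:nonv}. The letters $\fn$ and $\fm$ will denote
squarefree products of primes of $\cP$. Put $H_\fn:=K[\fr^j\fn]$. For $\fq\in\cP$ let $\Delta_\fq$ be
the cyclic group $(\cO_K/\fq)^\times/(\cO_F/\fq)^\times$ of order $q+1$, and choose a generator
$\sigma_\fq$.

If $b\in K^\times$ lies in $\wh F^\times(\wh\cO_F+\fr\wh\cO_K)^\times$, then $b/\bar b$ is a root of
unity congruent to $1$ modulo $\fr$, and so $b\in F^\times$. It follows that
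$\Gal(H_\fn/H)=\Delta_\fn:=\prod_{\fq|\fn}\Delta_\fq$. For $\fq|\fn$, both the decomposition and the
inertia group of $\fq$ in $\Gal(H_\fn/K)$ are equal to $\Delta_\fq$.

Set $x(\fn):=[z,g_0g\prod_{\fq|\fn}h_\fq]\in M(H_\fn)$ and $y_\fn:=ax(\fn)-x(\fn)\in J(H_\fn)$. Let
$\fn=\fm\fq$. The group $\Delta_\fq$ permutes simply transitively the neighbors of the vertex
$g_{0,\fq}$ in the tree at $\fq$. Hence
\begin{equation}\label{EE:norm}
\Tr_{\Delta_\fq}x(\fn)=T_\fq x(\fm).
\end{equation}
Let $\gamma\in\Gal(H_\fn/K)$. The point $\gamma x(\fm)$ is rational over $K_\fq$, so (\ref{EE:norm})
and Theorem \ref{T:red} b) show that the reductions at $\fq$ satisfy
\begin{equation}\label{EE:congr}
\ov{\gamma x(\fn)}=\varphi\,\ov{\gamma x(\fm)}.
\end{equation}
Finally put $\partial_\fq:=\sum_{i=1}^qi\sigma_\fq^i$ and $\partial_\fn:=\prod_{\fq|\fn}\partial_\fq$. We
have $(\sigma_\fq-1)\partial_\fq=q+1-\Tr_{\Delta_\fq}$.
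\end{Emp}

\begin{Emp}\label{E:sharp}
The image of $a$ in $\Gal(H_\fn/K)$ has $p$-power order, and $p\nmid m$. So each
$(\Z/m)[\Gal(H_\fn/K)]$-module $N$ is the direct sum of its $a$-invariants and of
$N^\sharp:=(a-1)N$. The latter is the kernel of the norm of $\langle a\rangle$, and the functor
$N\mapsto N^\sharp$ is exact.

Since $\Gal(K^{ab}/K)$ is commutative and $a$ acts trivially on $D$, the element $a$ acts trivially
on $H^i(\Gal(E'/E),D'^{\,G_{E'}})$ for all fields $K\subset E\subset E'\subset K^{ab}$ and all
subquotients $D'$ of $D$. Consequently, for $\fm|\fn$ and $D'=C$ or $D$, restriction gives an
isomorphism
\begin{equation}\label{EE:res}
H^1(H_\fm,D')^\sharp\xrightarrow{\ \sim\ }\bigl(H^1(H_\fn,D')^\sharp\bigr)^{\Delta_{\fn/\fm}},
\end{equation}
and there is an exact sequence
\begin{equation}\label{EE:ex}
0\to H^1(H_\fn,C)^\sharp\to H^1(H_\fn,D)^\sharp\to H^1(H_\fn,D/C)^\sharp.
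\end{equation}
\end{Emp}

\begin{Lem}
There is a unique class $\kappa_\fn\in H^1(H,C)^\sharp$ whose image in $H^1(H_\fn,D)$ is
$\delta(\partial_\fn y_\fn)$. We have $\kappa_1\neq0$.
\end{Lem}

\begin{proof}
The norm of $\langle a\rangle$ kills $y_\fn$, so $\delta(y_\fn)\in H^1(H_\fn,D)^\sharp$. The point $y_\fn$
lifts to $J_{U'}(K^{ab})$ for every level $U'$. As $\psi'$ is a congruence isogeny, it follows that
$\pi y_\fn\in\psi'A'(K^{ab})$. Thus the image of $\delta(y_\fn)$ in $H^1(H_\fn,D/C)$ is inflated from
$\Gal(K^{ab}/H_\fn)$. By \ref{E:sharp} it is $a$-invariant, hence zero. By (\ref{EE:ex}), we may view
$\delta(y_\fn)$ as an element of $H^1(H_\fn,C)^\sharp$.

For $\fn=\fm\fq$ the point $(\sigma_\fq-1)\partial_\fn y_\fn=\partial_\fm((q+1)y_\fn-T_\fq y_\fm)$ lies
in $mJ(H_\fn)$, by \ref{E:P}. So $\delta(\partial_\fn y_\fn)$ is $\Delta_\fn$-invariant, and we apply
(\ref{EE:res}). The last assertion is Proposition \ref{P:nonv}.
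\end{proof}

\begin{Prop}\label{P:fs}
Let $\fn=\fm\fq$ and $\gamma\in\Gal(H/K)$. The restriction of $\gamma\kappa_\fm$ to $G_{K_\fq}$ is an
unramified homomorphism $G_{K_\fq}\to C$. The restriction of $\gamma\kappa_\fn$ is a homomorphism
which factors through $\Delta_\fq$. They are related by
$$(\gamma\kappa_\fn)(\sigma_\fq)=\varepsilon\cdot(\gamma\kappa_\fm)(\Fr_\fq),$$
where $\varepsilon=\pm1$ is the scalar by which $\iota$ acts on $C$.
\end{Prop}

\begin{proof}
Lift $\gamma$ to $H_\fn$, and put $Q:=\gamma\partial_\fm y_\fm$, $Q':=\gamma\partial_\fm y_\fn$ and
$P:=\partial_\fq Q'$. We have $G_{K_\fq}\subset G_{H_\fm}$, and over $H_\fm$ the class $\gamma\kappa_\fm$
becomes $\delta(Q)$. This gives the first assertion.

By (\ref{EE:norm}), the point
$$Z:=\frac{q+1}mQ'-\frac{T_\fq}mQ\in J(H_\fn)$$
satisfies $mZ=(\sigma_\fq-1)P$ and $\Tr_{\Delta_\fq}Z=0$. Let $\tau\mapsto Z_\tau$ be the cocycle of
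$\Delta_\fq=\Gal(H_\fn/H_\fm)$ which sends $\sigma_\fq$ to $Z$, and let $mP_1=P$. Then
$$\xi(\tau):=(\tau-1)P_1-Z_\tau$$
is a cocycle $G_{H_\fm}\to J[m]$, which over $H_\fn$ becomes the Kummer cocycle of $P$. Its class
depends additively and $\Gal(H_\fn/K)$-equivariantly on the pair $(Q,Q')$, so it is killed by the
norm of $\langle a\rangle$. By (\ref{EE:res}), $\rho\xi$ represents the image of $\gamma\kappa_\fn$ in
$H^1(H_\fm,D)$.

Reduction at $\fq$ is injective on $J[m]$, so we may compute $\xi$ on $G_{K_\fq}$ in the special
fiber. By (\ref{EE:congr}), $\ov{Q'}=\varphi\ov Q$ and $\ov P=\frac{q(q+1)}2\varphi\ov Q$. As
$2m|q+1$, we can choose $P_1$ with reduction $\frac{q(q+1)}{2m}\varphi\ov Q$, which is rational over
$\F_{q^2}$. Then $\xi(\tau)$ reduces to $-\ov{Z_\tau}$ for $\tau\in G_{K_\fq}$. This proves the second
assertion.

Finally, $(q+1)\varphi-T_\fq=\varphi^\vee(\varphi^2-1)$. If $m\ov Q_1=\ov Q$, then
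$(\varphi^2-1)\ov Q_1$ lies in $J[m]$, and therefore
$$-\ov Z=-\varphi^\vee(\varphi^2-1)\ov Q_1=\varphi\,(\varphi^2-1)\ov Q_1.$$
Applying $\rho$, we get $(\gamma\kappa_\fn)(\sigma_\fq)=\varphi\bigl(\delta(Q)(\Fr_\fq)\bigr)$. It
remains to note that $\delta(Q)(\Fr_\fq)\in C$ and that $\varphi$ acts on $C$ as $\varepsilon$.
\end{proof}

\subsection{Reduction to a character}

The order of $\Gal(H/K)$ may be divisible by $\ell$. We therefore pass to a character by means of a
filtration, which is chosen for all the classes $\kappa_\fn$ simultaneously.

\begin{Emp}
Let $k/\F_\ell$ be a finite extension such that all simple modules over $R:=k[\Gal(H/K)]$ have
dimension one. Tensor products below are over $\F_\ell$. By Shapiro's lemma, we regard $\kappa_\fn$
as an element of $H^1(K,C\otimes R^\sharp)$. Its restriction to a closed subgroup $Z\subset G_H$ is the
element of $H^1(Z,C)\otimes R$ whose coordinates are the restrictions of the classes
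$\gamma\kappa_\fn$.

For each subquotient $P$ of $R^\sharp$, the element $a$ has no invariants on $C\otimes P$. Hence
$P\mapsto H^1(K,C\otimes P)$ is left exact on such modules. Let $I\subset R^\sharp$ be minimal among
the submodules for which $H^1(K,C\otimes I)$ contains all the $\kappa_\fn$. Since $\kappa_1\neq0$, we
have $I\neq0$. Choose a simple quotient $k(\eta)$ of $I$. Here $\eta$ is a character of $\Gal(H/K)$,
and $\eta(a)\neq1$ has odd order. Set
$$V:=C\otimes k(\eta),\qquad V^*:=\Hom(C,\mu_\ell)\otimes k(\eta^{-1}).$$
By the minimality of $I$, the images $\bar\kappa_\fn\in H^1(K,V)$ of the $\kappa_\fn$ are not all zero.
\end{Emp}

\begin{Emp}\label{E:loc}
Fix $\fn$. For each subquotient $P$ of $R^\sharp$ and each prime $w$ of $K$, lying above a prime $v$
of $F$, we define a subspace $\cL_w(P)\subset H^1(K_w,C\otimes P)$. Let $I_w$ be the inertia group.
Notice that $P$ is unramified at $w$ unless $v=\fr$.

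i) If $v\notin S$ and $v\nmid\fr\fn$, then $\cL_w(P)$ consists of the unramified classes.

ii) If $v\in S'$, then $K_w=F_v$, and $\cL_w(P)$ consists of the classes whose restriction to $I_w$
lies in $\Lambda_v^{nr}\otimes P\subset H^1(I_w,C)\otimes P$.

iii) If $v|\fD$, then $G_{K_w}$ acts trivially on $P$ by \ref{E:ring}. We put
$\cL_w(P):=(A'(K_w)/\psi A(K_w))\otimes P$.

iv) If $v|\fn$, then $\cL_w(P):=\Hom(\Delta_v,C\otimes P)$.

v) If $v=\fr$, then $\cL_w(P):=H^1(K_w,C\otimes P)$.

\noindent Let $\Sel_\fn\subset H^1(K,V)$ be the Selmer group defined by the spaces
$\cL_w:=\cL_w(k(\eta))$. Let $\Sel_\fn^*\subset H^1(K,V^*)$ be the one defined by their annihilators
under local duality.
\end{Emp}

\begin{Lem}\label{L:sel}
a) We have $\bar\kappa_\fn\in\Sel_\fn$.

b) Let $\fq\in\cP$ be prime to $\fn$. If $\bar\kappa_\fn(\Fr_\fq)\neq0$, then $\bar\kappa_{\fn\fq}$ is
ramified at $\fq$.
\end{Lem}

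\begin{proof}
The restriction of $\gamma\kappa_\fn$ to $H_\fn$ vanishes in $H^1(H_\fn,A)$. So it is the Kummer class,
with respect to $\psi$, of a point of $A'(H_\fn)$. The extension $H_\fn/K$ is unramified at $w$ in
cases i) and ii) and splits completely in case iii). Hence the localization of $\kappa_\fn$ lies in
$\cL_w(R^\sharp)$ in these cases. In case iv) the same holds by Proposition \ref{P:fs}.

Each of the conditions i)--iv) says that the restriction of a class to a certain group $Z$, acting
trivially on $P$, lies in $N\otimes P$, where $N\subset H^1(Z,C)$ does not depend on $P$. Such a
condition passes from $R^\sharp$ to the submodule $I$, and from $I$ to its quotient. This proves a).
In the same way the identity of Proposition \ref{P:fs}, which holds in $C\otimes R$, passes to
$C\otimes I$ and to $V$. This proves b).
\end{proof}

\begin{Prop}\label{P:GW}
For each $\fn$ we have $\dim_k\Sel_\fn-\dim_k\Sel_\fn^*\leq\chi(\psi)$.
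\end{Prop}

\begin{proof}
The element $a$ has no invariants on $V$ or $V^*$. So by the Greenberg--Wiles formula (see
\cite[8.7.9]{NSW}), the left hand side equals $\sum_wd_w$, where $w$ runs over all places of $K$ and
$d_w:=\dim\cL_w-\dim H^0(K_w,V)$.

Each of the $d$ complex places gives $d_w=-1$. In case i) we have $d_w=0$. In case iv) both
dimensions equal $1$. In case v) the groups $H^0(K_w,V)$ and $H^0(K_w,V^*)$ vanish and $w\nmid\ell$,
so $H^1(K_w,V)=0$ and $d_w=0$.

In case iii), formula (\ref{EE:sch}) and \ref{E:cher} give
$d_w=\log_\ell c_{K_w}(\psi)=2\lambda_v+e_v$.

In case ii), the unramified classes form a space of dimension $\dim H^0(K_w,V)$. Hence $d_w$ is at
most the dimension of the Frobenius invariants in $\Lambda_v^{nr}\otimes k(\eta)$. Since
$\eta(a)\neq1$, the choice made in \ref{E:a} shows that $\eta(\Fr_w)^{n_0}\neq1$. Thus
$d_w\leq\lambda_v$ by Lemma \ref{L:eig}. There are two primes $w$ above $v$.

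Adding these terms and comparing with (\ref{EE:chi}), we get the assertion.
\end{proof}

\subsection{Completion of the proof}

\begin{Prop}\label{P:dual}
If $\bar\kappa_\fn\neq0$, then $\Sel_\fn^*=0$.
\end{Prop}

\begin{proof}
Put $\kappa:=\bar\kappa_\fn$, and suppose that $u\in\Sel_\fn^*$ is non-zero. The field $L_1:=LH$ is
Galois over $F$, and $G_{L_1}$ acts trivially on $V$ and $V^*$. The image of $a$ in $\Gal(L_1/K)$ is
central, because $a$ is trivial on $L$ and $H/K$ is abelian. It acts on $V$ and $V^*$ by scalars
different from $1$. Hence the cohomology of $\Gal(L_1/K)$ with these coefficients vanishes, and
$\kappa$ and $u$ restrict to non-zero homomorphisms on $G_{L_1}$.

For $\tau\in G_{L_1}$ put $\kappa^\iota(\tau):=\kappa(\iota\tau\iota)$. The element $\iota a\iota$ acts on
$L_1$ as $a^{-1}$, so
$$\kappa(a\tau a^{-1})=\eta(a)\kappa(\tau),\qquad
\kappa^\iota(a\tau a^{-1})=\eta(a)^{-1}\kappa^\iota(\tau).$$
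Since $\eta(a)^2\neq1$, it follows that $\kappa+\kappa^\iota\neq0$. Similarly $u+u^\iota\neq0$. A group is
not a union of two proper subgroups, so there is $\tau\in G_{L_1}$ at which neither of these two
homomorphisms vanishes. In other words, $\kappa$ and $u$ are both non-zero at $(\iota\tau)^2$. By
Chebotarev's theorem, applied to $\iota\tau$ in a sufficiently large finite quotient of $G_F$, there is
a prime $\fq\in\cP$, not dividing $\fn$, with $\kappa(\Fr_\fq)\neq0$ and $u(\Fr_\fq)\neq0$.

The sum of the local pairings of $\bar\kappa_{\fn\fq}$ with $u$ is zero. By Lemma \ref{L:sel} a), all
the terms outside $\fq$ vanish. Over $K_\fq$ the modules $V$ and $V^*$ are trivial of dimension one,
the class $u$ is unramified and non-zero, and $\bar\kappa_{\fn\fq}$ is ramified by Lemma
\ref{L:sel} b). So the term at $\fq$ is not zero, a contradiction.
\end{proof}

Choose $\fn$ with $\bar\kappa_\fn\neq0$. Then $\Sel_\fn\neq0$ by Lemma \ref{L:sel}, and $\Sel_\fn^*=0$ by
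Proposition \ref{P:dual}. Proposition \ref{P:GW} gives $\chi(\psi)\geq1$, that is
$\fh(A)\geq\fh(A')+\log\ell$. The Main Theorem is proved.

\section{Applications}

Both applications use the Main Theorem in the following form, which is obtained from it by
induction on the number of factors.

\medskip
$(*)$ {\em If $A\to A_0$ is a composition of isogenies $\psi$ over $F$ of prime degrees, each
satisfying $\chi(\psi)<0$, then it is a congruence isogeny.}

\subsection{Proof of Theorem A}

Take $A_0=J$ and let $\pi$ be the identity. Let $\theta:(J/W)^\vee\to J$ be dual to the projection.
Its kernel is constant, so $\theta$ is a composition of isogenies $\psi$ of degree $\ell$ with
constant kernels. Since $\theta$ is \'etale on N\'eron models, each $\psi$ has $\lambda_v=0$ for all $v$.

Suppose that $e_\fp=1$ for one of these isogenies, so that its kernel is toric at $\fp$. Then
$\fp\nmid\ell$, because an isogeny of degree $\ell$ between split tori is not \'etale in
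characteristic $\ell$. The constant group $\Ker\psi$ is isomorphic to $\mu_\ell$ over the unramified
quadratic extension of $F_\fp$, hence $N\fp\equiv\pm1\pmod\ell$. Moreover, $W$ is not toric at $\fp$.
Indeed, otherwise $J\to J/W$ would induce an isomorphism of period lattices. Then $\theta$, and
with it $\psi$, would induce an isomorphism of tori.

Thus $e_\fp=1$ for at most $t$ primes $\fp$, and (\ref{EE:chi}) gives
$$\chi(\psi)\leq-d+t-(s-t)<0.$$
By $(*)$, $\theta$ is a congruence isogeny, which by \ref{E:nu} means that $W\subset\Sigma$. The last
assertion of the theorem follows by considering the primary components, since $t\leq s$.

\subsection{Proof of Theorem B}

\begin{Lem}\label{L:convex}
Let $E$ be isogenous to $E_0$, and let $\psi_i:E_i\to E$ $(i=1,2)$ be isogenies of prime degree
$\ell$ whose duals have different kernels. Then $\chi(\psi_1)+\chi(\psi_2)\geq0$.
\end{Lem}

\begin{proof}
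The fiber product of $\psi_1$ and $\psi_2$ is the multiplication $[\ell]:E\to E$. So over a local field
$F'$ the kernel of $[\ell]$ on points is the product of the kernels of the $\psi_i$, and its cokernel
embeds in the product of their cokernels. Hence
$c_{F'}([\ell])\leq c_{F'}(\psi_1)c_{F'}(\psi_2)$. Take $F'$ unramified of large degree over $F_v$, where
$v|\ell$. Then (\ref{EE:sch}) gives $\lambda_v(\psi_1)+\lambda_v(\psi_2)\geq[F_v:\Q_\ell]$.

For $\fp|\fD$, at most one of the two subgroups $\Ker\psi_i^\vee$ of the Tate curve $E$ is toric. By
Lemma \ref{L:odd}, we get $e_\fp(\psi_1)+e_\fp(\psi_2)\geq0$. Now use (\ref{EE:chi}).
\end{proof}

The isogeny class of $E_0$ is finite. Let $E_*$ be a curve in it at which $\fh$ is minimal.

\begin{Lem}\label{L:mono}
Let $Z\subset Z'$ be cyclic subgroups of $E_*$, defined over $F$, such that $[Z':Z]$ is a prime
$\ell$. Then $\psi:E_*/Z\to E_*/Z'$ satisfies $\chi(\psi)<0$.
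\end{Lem}

\begin{proof}
By (\ref{EE:chi}), an isogeny of degree prime to $\ell$ changes $\fh$ by an integral combination of
logarithms of primes different from $\ell$. Hence $\chi(\psi)$ does not change if we replace $Z$ and
$Z'$ by their $\ell$-primary parts. So assume that $|Z'|=\ell^n$, and let
$\psi_1,\dots,\psi_n=\psi$ be the successive factors of degree $\ell$ of $E_*\to E_*/Z'$.

We have $\chi(\psi_1)\leq0$ by minimality, so $\chi(\psi_1)<0$ by Lemma \ref{L:odd}. Lemma
\ref{L:convex}, applied to $\psi_i$ and $\psi_{i+1}^\vee$, gives $\chi(\psi_{i+1})\leq\chi(\psi_i)$.
\end{proof}

Every curve of the class is the quotient of $E_*$ by a cyclic subgroup. Hence Lemma \ref{L:mono}
shows that $E_*$ is the only point of minimum. Together with $(*)$, it also shows that the cyclic
isogeny $E_*\to E_0$ is a congruence isogeny. By \ref{E:nu}, the kernel of the dual isogeny
$E_0\to E_*$ lies in $\Sigma$. The last assertion of Theorem B follows from Lemma \ref{L:sigma}.

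\begin{Rem}\label{R:14}
Take $F=\Q$, $\fD=14$ and $\fN=1$. On the curves 14a1, \dots, 14a6 of Cremona's tables the values of
$e^\fh$ are proportional to $1,2,3,3,6,6$. Thus $E_*$ is 14a1, whereas $J$ is the $2$-isogenous
curve 14a2 (see \cite{GR}).
\end{Rem}

\subsection{A multiplicative subgroup outside the Shimura subgroup}\label{SS:ex}

\begin{Prop}
Let $F=\Q$, $\fD=11\cdot61$ and $\fN=2$. Then $J$ has a multiplicative subgroup isomorphic to
$\mu_5$, and $\Sigma$ has no element of order $5$.
\end{Prop}

\begin{proof}
The second assertion follows from Lemma \ref{L:sigma}. For the first one, consider the curve
$$E:\ y^2-31xy-32y=x^3-32x^2.$$
It is the member $b=32$ of the family $y^2+(1-b)xy-by=x^3-bx^2$, on which $(0,0)$ has order $5$.
The discriminant is $b^5(b^2-11b-1)=2^{25}\cdot11\cdot61$, and $c_4$ is odd. So $E$ is semistable of
conductor $2\cdot11\cdot61$. By modularity, the Jacquet--Langlands correspondence and Faltings'
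isogeny theorem, $E$ is isogenous to an optimal quotient $E_0$ of $J$.

Let $\psi:E\to E'$ be the quotient by $\langle(0,0)\rangle$. It is \'etale at $5$ by \cite{Ra}. The
groups $\Phi_{11}(E)$ and $\Phi_{61}(E)$ are trivial, so $e_{11}=e_{61}=1$ by Lemma \ref{L:odd}. Hence
$\chi(\psi)=1$.

Let $\psi_0:E_*\to E$ be a cyclic isogeny. By Lemma \ref{L:mono}, the composition $\psi\psi_0$ is not
cyclic, so it kills $E_*[5]$. Therefore $\psi_0$ maps $E_*[5]$ onto $\Ker\psi\cong\Z/5$, and the Weil
pairing shows that $E_*$ contains $\mu_5$. By Theorem B, the curves $E_*$ and $E_0$ are connected by
an isogeny of degree prime to $5$. Thus $\mu_5\subset E_0\subset J$. This subgroup is multiplicative,
because $J$ has good reduction at $5$.
\end{proof}

\end{document}
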